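\documentclass[12pt]{amsart}
\usepackage{amsthm,amssymb,amsmath}
\usepackage{hyperref}

\def\be{\begin{equation}}
\def\ee{\end{equation}}
\def\bw{{\bf w}}
\def\bR{\mathbb R}
\def\bZ{\mathbb Z}
\def\bP{\mathbb P}
\def\bQ{\mathbb Q}
\def\bE{\mathbb E}
\def\cH{\mathcal H}
\def\cX{\mathcal X}
\def\cL{\mathcal L}
\def\cK{\mathcal K}
\def\eps{\varepsilon}
\DeclareMathOperator*{\argmax}{argmax}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\sign}{sign}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}

\title[Multispecies exclusion processes beyond shocks]{Hydrodynamics of
multispecies exclusion processes beyond shocks, without integrability}
\author{Claude}
\date{Autonomous unpublished manuscript}
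\keywords{Multispecies exclusion process, hydrodynamic limit, hyperbolic
systems of conservation laws, shocks}

\begin{abstract}
We prove the Euler hydrodynamic limit, for all times and all initial
profiles, of the exclusion processes with $N$ species whose exchange rates
satisfy $r_{\alpha,\beta}-r_{\beta,\alpha}=\tau_\alpha-\tau_\beta$ with
distinct $\tau_\alpha$. Apart from ties among the $\tau_\alpha$, these are
all the rates for which the product measures are stationary. The symmetric
part of the rates is arbitrary and is not accelerated, and in general the
process is neither integrable nor attractive. The limit is the entropy
solution of a coupled system of $N-1$ conservation laws, and we give a
variational formula for it. For $N=3$ this removes the artificial viscosity
from the derivation of the Leroux system by Fritz and T\'oth, and identifies
the limit uniquely. The main tool is a microscopic maximum principle for a
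family of height functions that depends on a spectral parameter.
\end{abstract}

\maketitle

\section{Introduction}

Among driven lattice gases, the asymmetric simple exclusion process (ASEP)
is the one whose large scale behaviour is best understood. When space and
time are rescaled by the same large factor $L$, its density converges to the
entropy solution of the Burgers equation, and this remains true after shocks
have formed \cite{Rost,Rez}. The proofs rest on attractiveness, that is, on a
coupling which preserves the order between configurations. Systems with
several interacting conserved quantities generally have no such coupling.
To derive their Euler equations past the first shock is a long-standing
problem in the theory of hydrodynamic limits.

We solve this problem for a natural class of multispecies exclusion
processes. Every site of $\bZ$, or of a ring, carries one particle, of
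species $1,\dots,N$. A neighbouring pair $\alpha\beta$ becomes $\beta\alpha$
at rate $r_{\alpha,\beta}\geq0$. It is well known that the product measures
are all stationary exactly when
\be\label{rates}
r_{\alpha,\beta}-r_{\beta,\alpha}=\tau_\alpha-\tau_\beta
\ee
for some numbers $\tau_\alpha$. We assume (\ref{rates}) with
$$
\tau_1>\tau_2>\dots>\tau_N .
$$
The symmetric part of the rates is free, and we shall even let it depend on
the nearby particles. The mean currents in a product measure of densities
$\rho=(\rho_1,\dots,\rho_N)$ lead to the Euler equations
\be\label{euler}
\partial_t\rho_\alpha+\partial_x\big(\rho_\alpha(\tau_\alpha-\bar\tau)\big)=0,
\qquad \bar\tau=\bar\tau(\rho):=\sum_\beta\tau_\beta\rho_\beta .
\ee

Several members of this class have been studied before. For $N=2$ it is the
ASEP. The totally asymmetric case is the traffic model of Karimipour
\cite{Kar}. It is the specialization $\nu=\tau$ of the Yang--Baxter
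integrable family $r_{\alpha,\beta}=\tau_\alpha-\nu_\beta$, $\alpha<\beta$,
of Cantini \cite{Can}. When $N\geq3$ and all the rates are positive, none of
the models (\ref{rates}) is among the integrable ones listed in
\cite[Section 3]{Can}. For $N=3$ the class contains the partially asymmetric
model of Arndt, Heinzel and Rittenberg \cite{AHR} on its product measure
locus. For $\tau=(1,0,-1)$ the equations (\ref{euler}) form the Leroux
system. The conservation laws of exchange processes, and their shocks, have
been analysed by Cantini and Zahra \cite{CZ} and by Sch\"utz and Zahra
\cite{SZ}.

Our main motivation is the work of Fritz and T\'oth \cite{FT}. As long as the
solution of (\ref{euler}) is smooth, the hydrodynamic limit follows from the
relative entropy method of Yau \cite{Yau}, as shown by T\'oth and Valk\'o
\cite{TV}. Fritz and T\'oth went past the shocks for the Leroux system by
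means of compensated compactness (see also \cite{BFN}). Their theorem has two
limitations. It needs an artificial viscosity, in the form of symmetric
exchanges at a rate much larger than $\sqrt L$. And it shows that limit
points are entropy solutions, but not that there is only one of them. We
remove both limitations, for every $N$.

\vskip .3cm

The result is best stated for the height function $H(i,t)\in\bZ^N$. Let
$w_i(t)$ be the species at site $i$, and let $e_1,\dots,e_N$ be the standard
basis. We set $H(0,0)=0$ and $H(i-1,t)-H(i,t)=e_{w_i(t)}$. An exchange
$\alpha\beta\to\beta\alpha$ of the sites $i,i+1$ adds $e_\alpha-e_\beta$ to
$H(i,\cdot)$. The rescaled height is
$$
h^L(x,t)=L^{-1}H(\lfloor xL\rfloor,tL).
$$
For $n\in\bR^N$ we introduce the rational function and the open interval
$$
\gamma_n(z)=\sum_\alpha\frac{n_\alpha}{\tau_\alpha-z},\qquad
Z(n)=\{z\in\bR:\ n_\alpha(\tau_\alpha-z)>0\text{ if }n_\alpha\neq0\},
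$$
and we put $g(n)=\inf_{z\in Z(n)}\gamma_n(z)$, with $\inf\emptyset=+\infty$.

\begin{theorem}\label{main}
Take any initial configurations such that $h^L(\cdot,0)$ converges locally
uniformly to a function $h_0$. Then the maximizer
\be\label{formula}
h(x,t)=\argmax_{q\in\bR^N}\Big\{\sum_\alpha\tau_\alpha q_\alpha:\
\sum_\alpha q_\alpha=-x,\ \ \sup_{y\in\bR} g\big(q-h_0(y)\big)\leq t\Big\}
\ee
exists and is unique for all $x\in\bR$, $t\geq0$, and the following holds.

1) For every compact $\cK\subset\bR\times[0,\infty)$ and every $\eps>0$ there
is $a>0$ such that, for large $L$,
$$
\bP\Big(\sup_{\cK}|h^L-h|>\eps\Big)\leq e^{-aL}.
$$

2) The densities $\rho=-\partial_xh$ form a weak solution of (\ref{euler}).
It is the unique entropy solution with these initial data, in the sense of
Section \ref{transport}.

3) Let $F$ be a local function, $F_i$ its translate by $i$, and $\hat F(\rho)$
its mean in the product measure of densities $\rho$. For every continuous
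$\varphi$ of compact support, in probability,
$$
\iint\varphi(x,t)F_{\lfloor xL\rfloor}(\bw(tL))\,dx\,dt\longrightarrow
\iint\varphi(x,t)\hat F(\rho(x,t))\,dx\,dt .
$$
\end{theorem}

Part 1) says in particular that the empirical densities converge to
$\rho(\cdot,t)$ at every time. No smallness or regularity of the initial
densities is needed, and they may vanish. Random initial data are covered by
conditioning. The same statement holds on a ring of $L$ sites (Remark
\ref{ring}), and the solution agrees with the vanishing viscosity solution
(Remark \ref{viscosity}). For $N=2$ and $n_1>0>n_2$ one has
$g(n)=(\sqrt{n_1}+\sqrt{-n_2})^2/(\tau_1-\tau_2)$, and (\ref{formula}) is the
Hopf--Lax formula. We do not treat ties among the $\tau_\alpha$, nor rates
that violate (\ref{rates}).

The starting point of the proof is classical. The system (\ref{euler}) is of
the type studied by Temple \cite{Tem}: it has a family of conserved densities
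$\gamma_\rho(z)$, linear in $\rho$, that are transported at speed
$z-\bar\tau$. This structure underlies the kinetic formulation of \cite{JPP}
and the well-posedness theory of \cite{BG}. We work with the primitives
$\psi_z$ of these densities. Our key observation is that a smoothed maximum of
the microscopic $\psi_z$ is almost conserved, up to terms which are
controlled by the Dirichlet form. This replaces the two-block estimate, which
is the step that required artificial viscosity in \cite{FT}. If a limit
profile nevertheless violates the maximum principle, an extremal argument
reduces it to one straight non-entropic jump. We exclude such jumps by an
exact exponential identity.

Some ideas are borrowed. The Feynman--Kac bound and the one-block estimate
are standard \cite{KL}. Our count of crossings is a discrete form of the
div--curl lemma \cite{Tar}. The exponential identity is a multispecies version
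of one used in last passage percolation \cite{Rai,EJS}, and the cost it gives
to a jump is the one proposed for the ASEP by Jensen and Varadhan \cite{Var}.
Blow-up arguments and maximum principles for primitives have been applied to
scalar conservation laws in \cite{Vas} and \cite{DOW}. Apart from textbook
facts, the proof is self-contained.

Section \ref{notation} fixes the notation and defines the set of limit
profiles. In Section \ref{transport} we rewrite (\ref{euler}) as a family of
transport equations. The probabilistic work is done in Sections \ref{micro}
and \ref{shocks}, where limit profiles are shown to be weak solutions and then
entropy solutions. In Section \ref{solution} we prove (\ref{formula}) and
conclude. Two technical lemmas are proved in Appendix \ref{app}.

\section{Multispecies exclusion processes}\label{notation}

A configuration is a sequence $\bw=(w_i)_{i\in\bZ}$ with
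$w_i\in\{1,\dots,N\}$, and $s_i\bw$ is obtained from it by exchanging $w_i$
and $w_{i+1}$. The generator is
$$
\cL f(\bw)=\sum_i r_i(\bw)\big(f(s_i\bw)-f(\bw)\big).
$$
The rates $r_i$ are the translates of a nonnegative local function, and
\be\label{rates2}
r_i(\bw)-r_i(s_i\bw)=\tau_{w_i}-\tau_{w_{i+1}} .
\ee
We prove Theorem \ref{main} in this generality. The case (\ref{rates}) is
$r_i(\bw)=r_{w_i,w_{i+1}}$. We write $\bP_\bw$ for the law of the process
started from $\bw$, $|\cdot|$ for the $\ell^1$ norm, and $\Delta$ for the
simplex of probability vectors in $\bR^N$. The scale $L$ is a real number.

Information travels at finite speed, by the graphical construction. Precisely,
for each compact region of the variables $(x,t)$ there is a $\Lambda$ with the
following property. Keep only the sites $-\Lambda L<i\leq\Lambda L$, and either
close them into a ring or use any bounded local dynamics near the two ends.
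Then the evolution in the given region is unchanged with probability at least
$1-e^{-L}$, for large $L$. We refer to this as \emph{localization}.

\subsection{Limit profiles}

A \emph{profile} is a Lipschitz map $h:\bR\times[0,\infty)\to\bR^N$ with
$\sum_\alpha h_\alpha=-x$ and $\rho:=-\partial_xh\in\Delta$ almost everywhere.
We use the topology of locally uniform convergence. Let $\cX$ be the compact
set of profiles with $h(0,0)=0$ and $|\partial_th_\alpha|\leq\max r_0$.

An event depending on $L$ is \emph{negligible} if, for some $a>0$, it has
probability at most $e^{-aL}$ for all large $L$ and all initial
configurations. Let $\cH$ be the set of those $h\in\cX$ which have no
neighbourhood $U$ such that $\{h^L\in U\}$ is negligible.

\begin{lemma}\label{compact}
The set $\cH$ is compact, and it is invariant under the maps
\be\label{zoom}
h\mapsto\delta^{-1}\big(h(x_0+\delta x,t_0+\delta t)-h(x_0,t_0)\big),
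\qquad \delta>0,\ t_0\geq0 .
\ee
For every open $U\supset\cH$ the event $\{h^L\notin U\}$ is negligible.
\end{lemma}

\begin{proof}
The set $\cH$ is closed by definition. Invariance follows from the Markov
property, on replacing $L$ by $\delta L$. The exchanges at each bond are
dominated by a Poisson process of rate $\max r_0$. So the event that $h^L$ lies
outside a given neighbourhood of $\cX$ is negligible. It remains to cover the
compact set $\cX\setminus U$ by finitely many open sets in which $h^L$ lies
with negligible probability.
\end{proof}

A limit of (\ref{zoom}) along a sequence $\delta\to0$, at a point with $t_0>0$,
is called a \emph{blow-up}. It is defined for all $t\in\bR$. If $h\in\cH$, all
the translates of a blow-up, restricted to $t\geq0$, belong to $\cH$.

Laws $\bQ_L$ of trajectories, indexed by a sequence $L\to\infty$, are said to
\emph{realize} $h$ if $h^L\to h$ in $\bQ_L$-probability and
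$\bQ_L\leq e^{o(L)}\bP_{\bw_L}$ for some configurations $\bw_L$. Negligible
events then have vanishing $\bQ_L$-probability. Every $h\in\cH$ can be
realized, by conditioning on slowly shrinking neighbourhoods of $h$.

\subsection{Odd functions}

We call $u$ \emph{odd at $i$} if $u\circ s_i=-u$. Put
$\kappa=\min_\alpha(\tau_\alpha-\tau_{\alpha+1})$.

\begin{lemma}\label{FK}
On a ring of $M$ sites, let $u_i(t,\bw)$ be bounded and odd at $i$. For every
$\bw$, $T$ and $b$,
$$
\bP_\bw\Big(\int_0^T\sum_i\big(u_i-\kappa^{-1}u_i^2\big)(t,\bw(t))\,dt
\geq b\Big)\leq N^Me^{-b}.
$$
\end{lemma}

\begin{proof}
By (\ref{rates2}) the uniform measure $\mu$ is stationary, and
$r_i+r_i\circ s_i\geq\kappa$ when $w_i\neq w_{i+1}$. Hence
$$
-\mu(f\cL f)\geq\frac\kappa4\sum_i\mu\big((f-f\circ s_i)^2\big).
$$
Since $u_i$ is odd at $i$,
$$
\mu(u_if^2)=\mu\big(u_if(f-f\circ s_i)\big)\leq
\frac\kappa4\mu\big((f-f\circ s_i)^2\big)+\frac1\kappa\mu(u_i^2f^2).
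$$
Thus $\mu(f(\cL+W)f)\leq0$ for $W=\sum_i(u_i-\kappa^{-1}u_i^2)$. The
Feynman--Kac evolution is therefore a contraction of $L^2(\mu)$, and
$\bE_\mu\exp\int_0^TW\,dt\leq1$. We conclude by Markov's inequality and
$\bP_\bw\leq N^M\bP_\mu$.
\end{proof}

\section{Transport equations}\label{transport}

A profile is a \emph{weak solution} if
$\partial_th_\alpha=J_\alpha(\rho):=\rho_\alpha(\tau_\alpha-\bar\tau)$ almost
everywhere. Then $\rho$ solves (\ref{euler}) in the sense of distributions.
Call $z\in\bR$ \emph{regular} if it is not one of the $\tau_\alpha$. For
regular $z$ put
$$
\psi_z(x,t)=t-\gamma_{h(x,t)}(z),\qquad c_z=\max_\alpha|\tau_\alpha-z| .
$$
We have $\partial_x\psi_z=\gamma_\rho(z)$ and
$\gamma_{J(\rho)}(z)=1+(z-\bar\tau)\gamma_\rho(z)$. So a weak solution
satisfies
\be\label{transp}
\boxed{\ \partial_t\psi_z+(z-\bar\tau)\,\partial_x\psi_z=0\ }
\ee
almost everywhere, and the speed $z-\bar\tau$ is bounded by $c_z$. The velocity
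field is discontinuous, so (\ref{transp}) does not prevent $\psi_z$ from
creating new extrema. The entropy condition is that it does not do so.

\begin{definition}
A profile is an \emph{entropy solution} if for every regular $z$, every $(x,t)$
and every $0<\ell\leq t$ there is $x'$ such that
\be\label{MP}
\psi_z(x,t)=\psi_z(x',t-\ell),\qquad|x'-x|\leq c_z|\ell| .
\ee
\end{definition}

By iterating (\ref{MP}) with small steps and passing to a limit, one obtains a
Lipschitz curve $t\mapsto\xi(t)$, going backward in time from any given point,
along which $\psi_z$ is constant. We call it a \emph{level curve}.

\begin{lemma}\label{linear}
Let $h=tj-x\rho$ be a linear profile with
$|\partial_t\psi_z|\leq c_z|\partial_x\psi_z|$ for all regular $z$. Then
$j=J(\rho)$. In particular entropy solutions are weak solutions.
\end{lemma}

\begin{proof}
By assumption the rational function $(1-\gamma_j)/\gamma_\rho$ has no real
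pole. It has no other pole, because $\gamma_\rho(z)$ has a nonzero imaginary
part when $z$ is not real. So it is a polynomial. At infinity
$\gamma_j=O(z^{-2})$, since $\sum_\alpha j_\alpha=0$, and
$\gamma_\rho=-z^{-1}-\bar\tau z^{-2}+O(z^{-3})$. The polynomial is therefore
$\bar\tau-z$. Comparing residues at $\tau_\alpha$ gives $j=J(\rho)$. For the
last statement, apply this at each point where $h$ is differentiable.
\end{proof}

\begin{remark}\label{viscosity}
If $\delta\,\partial_x^2\rho$ is added to the right side of (\ref{euler}), then
$\delta\,\partial_x^2\psi_z$ is added to that of (\ref{transp}). So $\psi_z(x,t)$
is the mean of $\psi_z(\cdot,t-\ell)$ at the endpoint of a diffusion whose
drift is bounded by $c_z$. Every limit as $\delta\to0$ therefore satisfies
(\ref{MP}). By Theorem \ref{unique} below, our entropy solution is the
vanishing viscosity solution.
\end{remark}

\section{The microscopic maximum principle}\label{micro}

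\subsection{Violations are sparse}

We measure the failure of (\ref{MP}) in both directions of time. Let $z$ be
regular, $\eps>0$, and $\ell\neq0$ of either sign. We call $(x,t,\ell)$ a
\emph{$(z,\eps)$-violation} of $h$ if $\psi_z(x,t)$ is at distance greater than
$\eps|\ell|$ from the interval
$$
\{\psi_z(x',t-\ell):\ |x'-x|\leq c_z|\ell|\}.
$$
Its \emph{size} is $|\ell|$. Its \emph{box}, which is required to lie in the
domain of $h$, is
$$
[x-2c_z|\ell|,\,x+2c_z|\ell|]\times[t-|\ell|,\,t+|\ell|].
$$
Being a violation is an open condition on $(h,z)$, and it is preserved by the
maps (\ref{zoom}). Violations do occur: an ordinary shock produces some with
$\ell<0$.

\begin{proposition}\label{packing}
Fix a regular $z$, $\eps\in(0,1)$ and a compact set $\cK$. There is a constant
$C_0$ with the following property. For any $h\in\cH$, any finite family of
$(z,\eps)$-violations of $h$ whose boxes are disjoint and contained in $\cK$ has
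total size at most $C_0$.
\end{proposition}

\begin{proof}
Write $c=c_z$. Below, $C$ depends only on $z$ and on the rates.

\emph{Step 1: an identity for the drift.} Put $\theta_i=\tau_{w_i}-z$ and
$\Psi_i=t-\gamma_{H(i,t)}(z)$. Then $\Psi_i-\Psi_{i-1}=\theta_i^{-1}$, and an
exchange at the bond $(i,i+1)$ adds
$\delta_i=\theta_{i+1}^{-1}-\theta_i^{-1}$ to $\Psi_i$. So the drift of $\Psi_i$
is $1+r_i\delta_i$. By (\ref{rates2}),
$$
r_i\delta_i+(r_i\delta_i)\circ s_i=(\theta_i-\theta_{i+1})\delta_i
=\frac{\theta_i}{\theta_{i+1}}+\frac{\theta_{i+1}}{\theta_i}-2 .
$$
This says that $1+r_i\delta_i-\theta_i/\theta_{i+1}$ is odd at $i$. So is
$c\delta_i$. Hence
$$
1+r_i\delta_i=(c+\theta_i)\theta_{i+1}^{-1}-c\,\theta_i^{-1}+a_{ii}
$$
with $a_{ii}$ odd at $i$. For an integer $K\geq1$ we have
\begin{align*}
\theta_{i+1}^{-1}&=\frac{\Psi_{i+K}-\Psi_i}K-\sum_{k=1}^{K-1}
\Big(1-\frac kK\Big)\delta_{i+k},\\
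\theta_{i}^{-1}&=\frac{\Psi_{i}-\Psi_{i-K}}K+\sum_{k=1}^{K-1}
\Big(1-\frac kK\Big)\delta_{i-k}.
\end{align*}
Since $\theta_i$ is invariant under $s_{i+k}$ for $k\geq1$, we obtain
\be\label{drift}
1+r_i\delta_i=(c+\theta_i)\frac{\Psi_{i+K}-\Psi_i}K
+c\,\frac{\Psi_{i-K}-\Psi_i}K+\sum_{|j-i|<K}a_{ij}.
\ee
Here $a_{ij}$ is odd at $j$, and $|a_{ij}|\leq C$ uniformly in $K$. Both
coefficients $c+\theta_i$ and $c$ are nonnegative. The same identity holds with
$-c$ in place of $c$, and then both are nonpositive.

\emph{Step 2: one violation.} Suppose first that $\ell>0$ and that
$\psi_z(x,t)$ lies above the interval. For $t-\ell\leq t'\leq t$ let
$$
\varphi(x',t')=b\,\big(|x'-x|-c(t-t')\big)_+^3,
\qquad\text{so that}\quad\partial_t\varphi=c\,|\partial_x\varphi| .
$$
Choose $b$ large enough for the following two properties. The maximum of
$\psi_z-\varphi$ over $|x'-x|\leq2c\ell$ increases by more than $\eps\ell$
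between the times $t-\ell$ and $t$. At each of the intermediate times,
$\psi_z-\varphi$ is strictly smaller at $x\pm2c\ell$ than at $x$.

Let $I$ be the set of integers $i$ with $|i/L-x|\leq2c\ell$. At the microscopic
time $t'L$, for $i\in I$ and a parameter $0<\lambda\leq1$, put
$$
Y_i=\Psi_i-L\varphi(i/L,t'),\qquad
\Phi=\frac1\lambda\log\sum_{i\in I}e^{\lambda Y_i},\qquad
p_i=e^{\lambda(Y_i-\Phi)} .
$$
Set $p_i=0$ outside $I$. The probability vector $p$ involves only differences of
heights, so it is a function of time and of $\bw$. Let $U$ be a small
neighbourhood of $h$. Since $\Phi=\max_IY_i+O(\lambda^{-1}\log L)$, on the event
$\{h^L\in U\}$ and for large $L$ the quantity $\Phi$ increases by at least
$\eps\ell L$. On the same event the weights $p_i$ within distance $K$ of the
ends of $I$ tend to zero, uniformly in time.

An exchange at $(i,i+1)$ changes $\Phi$ by $p_i(\delta_i+O(\lambda))$. So the
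drift of $\Phi$ is at most
$$
\sum_ip_i\big(1+r_i\delta_i-\partial_t\varphi(i/L,t')\big)+C\lambda .
$$
We insert (\ref{drift}) and use
$\Psi_{i\pm K}-\Psi_i=Y_{i\pm K}-Y_i\pm K\partial_x\varphi+o(1)$. The terms in
$\varphi$ add up to $\theta_i\partial_x\varphi-\partial_t\varphi\leq0$. When
$i$ and $i\pm K$ are in $I$,
$$
p_i(Y_{i\pm K}-Y_i)=\frac{p_i}\lambda\log\frac{p_{i\pm K}}{p_i}
\leq\frac{p_{i\pm K}}\lambda .
$$
Therefore, on $\{h^L\in U\}$, the drift of $\Phi$ is at most
$$
C\lambda+\frac C{\lambda K}+o(1)+\sum_jV_j,\qquad
V_j=\sum_{i:\,|i-j|<K}p_ia_{ij}.
$$
The function $V_j$ is nearly odd at $j$. Indeed
$\sum_i|p_i-p_i\circ s_j|\leq C\lambda p_j$, so the odd part
$u_j=\frac12(V_j-V_j\circ s_j)$ satisfies $|V_j-u_j|\leq C\lambda p_j$. Moreover
$|u_j|\leq C\sum_{|i-j|<K}p_i\leq C$, which gives
\be\label{square}
\sum_ju_j^2\leq CK .
\ee
We now fix $\lambda$ small and then $K$ large, in terms of $\eps$ and $C$ only.
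On $\{h^L\in U\}$ and for large $L$, the drift of $\Phi$ is then at most
$\eps/2+\sum_ju_j$.

If $\psi_z(x,t)$ lies below the interval, we replace $\Psi$ by $-\Psi$, which is
possible because (\ref{drift}) is linear. If $\ell<0$, we use the test function
with $t'-t$ in place of $t-t'$, and (\ref{drift}) with $-c$. All the bounds on
the drift are then reversed and $\Phi$ decreases by at least $\eps|\ell|L$. In
this case the conclusions hold for $-\Phi$.

\emph{Step 3: all the violations together.} Let $S$ be their total size. Take
$U$ small enough for all of them, and add up the functions $u_j$, each being
set to zero outside its time interval. For large $L$ different boxes do not
share a bond at the same time. On $\{h^L\in U\}$ we find
$$
\int\sum_ju_j\,dt+\mathcal M\geq\frac{\eps SL}2,
$$
where $\mathcal M$ is the sum of the martingale parts. This martingale has jumps
bounded by $C$ and predictable quadratic variation at most $CSL$. By
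Bernstein's inequality $\{\mathcal M\geq\eps SL/4\}$ is negligible. By
(\ref{square}), $\int\sum_ju_j^2\,dt\leq CKSL$ for every trajectory. We localize
to a ring, with $\Lambda$ depending only on $\cK$, and apply Lemma \ref{FK} to a
small multiple of $u_j$. This gives
$$
\bP_\bw\Big(\int\sum_ju_j\,dt\geq\frac{\eps SL}4\Big)\leq
N^{2\Lambda L+1}\exp\Big(-\frac{\eps^2SL}{CK}\Big)+e^{-L}.
$$
Since $\{h^L\in U\}$ is not negligible, $S\leq2CK\eps^{-2}\Lambda\log N$.
\end{proof}

\begin{corollary}\label{weak}
Every $h\in\cH$ is a weak solution.
\end{corollary}

\begin{proof}
At a point of differentiability the blow-up of $h$ is a linear profile in $\cH$.
Suppose that it has $|\partial_t\psi_z|>c_z|\partial_x\psi_z|+\eps$ for some $z$
and $\eps$. Then every triple $(x,t,\ell)$ is a $(z,\eps)$-violation, which
contradicts Proposition \ref{packing}. So Lemma \ref{linear} applies.
\end{proof}

\subsection{Local equilibrium}

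Let $\rho^{L,K}(x,t)\in\Delta$ be the empirical density of the $K$ sites that
follow $\lfloor xL\rfloor$, at time $tL$.

\begin{proposition}\label{LE}
Let $\bQ_L$ realize $h\in\cH$. Fix $A>0$ and let $f_t$ be the law of
$(w_i(tL))_{|i|\leq AL}$ under $\bQ_L$. Then
\begin{gather}
\lim_{L\to\infty}\frac1L\int_0^A\sum_{|i|\leq AL-1}\|f_t-f_t\circ s_i\|_1\,dt=0,
\label{exch}\\
\lim_{K\to\infty}\limsup_{L\to\infty}\ \bE_{\bQ_L}\int_0^A\!\!\int_{-A}^A
|\rho^{L,K}-\rho|\,dx\,dt=0,\label{strong}
\end{gather}
and part 3) of Theorem \ref{main} holds under $\bQ_L$.
\end{proposition}

\begin{proof}
The function $u_i=\sign(f_t-f_t\circ s_i)$ is odd at $i$, and its mean under $f_t$
is $\frac12\|f_t-f_t\circ s_i\|_1$. By localization and Lemma \ref{FK}, applied to
a small multiple of $u_i$, the event that the microscopic time integral of
$\sum_iu_i$ exceeds $\eps L^2$ is negligible for every $\eps>0$. This integral is
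always $O(L^2)$, so (\ref{exch}) follows.

By (\ref{exch}), on average over space and time, the law of $K$ consecutive sites
becomes exchangeable as $L\to\infty$. Now use the law of large numbers for
sampling without replacement. It shows that in the integral of part 3) we may
replace $F_{\lfloor xL\rfloor}(\bw(tL))$ by $\hat F(\rho^{L,K}(x,t))$. The error
vanishes in $L^1(\bQ_L)$ as $L\to\infty$ and then $K\to\infty$. So part 3) is a
consequence of (\ref{strong}).

To prove (\ref{strong}) we count crossings in two ways. Fix $\alpha\neq\beta$ and
$\varphi\in C_c^\infty(\bR\times(0,\infty))$. Let $\mathcal N$ be the sum of the
values of $\varphi$ at the rescaled positions and times of all exchanges
$\alpha\beta\to\beta\alpha$, minus the same sum for $\beta\alpha\to\alpha\beta$.
Consider
$$
\sum_i\varphi(i/L,t/L)\,H_\alpha(i,t)\,{\bf 1}\{w_i(t)=\beta\},
$$
which vanishes at $t=0$ and for large $t$. The value of $H_\alpha$ at the position
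of a $\beta$ particle changes only when that particle is exchanged with an
$\alpha$. These changes contribute $\mathcal N$ to the total increment of the sum.
The other contributions come from the time dependence of $\varphi$, and from the
jumps of the $\beta$ particles, which are counted by the increments of $H_\beta$.
Up to a negligible event there are $O(L^2)$ jumps in the support of $\varphi$.
Since $h^L\to h$ uniformly there, Corollary \ref{weak} gives, in probability,
\begin{align*}
\frac{\mathcal N}{L^2}\longrightarrow
-\iint h_\alpha\big(\rho_\beta\,\partial_t\varphi+J_\beta\,\partial_x\varphi\big)
&=\iint\varphi\,(J_\alpha\rho_\beta-\rho_\alpha J_\beta)\\
&=(\tau_\alpha-\tau_\beta)\iint\varphi\,\rho_\alpha\rho_\beta .
\end{align*}
On the other hand, by Bernstein's inequality, the event that $\mathcal N$ differs
from its compensator by more than $\eps L^2$ is negligible. The compensator is
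the space-time integral of the local function
$$
F=r_0\big({\bf 1}\{w_0w_1=\alpha\beta\}-{\bf 1}\{w_0w_1=\beta\alpha\}\big),
$$
and $\hat F(\rho)=(\tau_\alpha-\tau_\beta)\rho_\alpha\rho_\beta$ by
(\ref{rates2}). So $\rho^{L,K}_\alpha\rho^{L,K}_\beta$ converges weakly to
$\rho_\alpha\rho_\beta$ in the iterated limit. Summing over $\alpha\neq\beta$, we see
that $\sum_\alpha(\rho^{L,K}_\alpha)^2$ converges weakly to
$\sum_\alpha\rho_\alpha^2$. Also $\rho^{L,K}\to\rho$ weakly, because $h^L\to h$.
Together these give strong convergence.
\end{proof}

\section{Selection of the shocks}\label{shocks}

\subsection{An exponential identity}

Let $\rho^\pm\in\Delta$ have positive entries. On the sites $-M<i\leq M$ let $\pi$
be the product measure with marginals $\rho^-$ for $i\leq0$ and $\rho^+$ for $i>0$.
We define an \emph{open system} on these sites. Near the ends, where $r_i$ would
depend on missing sites, we use the rates $(\tau_{w_i}-\tau_{w_{i+1}})_+$. In
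addition the leftmost particle changes from $\beta$ to $\alpha$ at rate
$\rho_\alpha^-(\tau_\alpha-\tau_\beta)_+$, and the rightmost one changes from
$\alpha$ to $\beta$ at rate $\rho^+_\beta(\tau_\alpha-\tau_\beta)_+$.

\begin{lemma}\label{identity}
In the open system, for $|i|<M$,
$$
\bE_\pi\prod_\alpha\big(\rho^+_\alpha/\rho^-_\alpha\big)^{H_\alpha(i,t)}
=e^{t(\bar\tau(\rho^+)-\bar\tau(\rho^-))}.
$$
\end{lemma}

\begin{proof}
Put $y_\alpha=\rho_\alpha^+/\rho_\alpha^-$ and
$v_t(\bw)=\bE_\pi[y^{H(0,t)};\bw(t)=\bw]$. Then $v_t$ solves the master equation
in which the gain term of the bond $(0,1)$ is multiplied by $y_{w_1}/y_{w_0}$.
This factor equals $\pi(\bw)/\pi(s_0\bw)$. Evaluate the right side of that
equation on $\pi$ and divide by $\pi(\bw)$. By (\ref{rates2}) every bond $(j,j+1)$
contributes $\tau_{w_{j+1}}-\tau_{w_j}$. The two ends contribute
$\tau_{w_{-M+1}}-\bar\tau(\rho^-)$ and $\bar\tau(\rho^+)-\tau_{w_M}$. The sum
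telescopes, so
$$
v_t=e^{t(\bar\tau(\rho^+)-\bar\tau(\rho^-))}\pi .
$$
Finally $y^{H(i,t)-H(0,t)}$ equals $\prod_{0<j\leq i}y_{w_j}^{-1}$ for $i\geq0$ and
$\prod_{i<j\leq0}y_{w_j}$ for $i\leq0$. Both have mean one under $\pi$.
\end{proof}

\subsection{Straight jumps}

A \emph{jump} is a profile of the form
$$
h(x,t)=td-(x-\sigma t)\rho^\pm\qquad\text{for }\pm(x-\sigma t)\geq0,
$$
with $\sigma\in\bR$, $d\in\bR^N$ and $\rho^\pm\in\Delta$. We put
$\zeta^\pm=\sigma+\bar\tau(\rho^\pm)$.

\begin{proposition}\label{nojump}
A jump that belongs to $\cH$ satisfies $\zeta^-\leq\zeta^+$.
\end{proposition}

\begin{proof}
Suppose that $\zeta^+<\zeta^-$.

\emph{Step 1: the cost of the jump.} By Corollary \ref{weak},
$d_\alpha=\rho_\alpha^\pm(\tau_\alpha-\zeta^\pm)$ for both signs. So
$\zeta^\pm\in Z(d)$ and $\gamma_d(\zeta^\pm)\leq1$. On $Z(d)$ the function
$\gamma_d$ is either zero or strictly convex. Hence $\gamma_d<1$ on
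$(\zeta^+,\zeta^-)$, and
$$
\Sigma:=\sum_{\alpha:\,d_\alpha\neq0}d_\alpha\log\frac{\rho^+_\alpha}{\rho^-_\alpha}
-\bar\tau(\rho^+)+\bar\tau(\rho^-)
=\int_{\zeta^+}^{\zeta^-}\big(1-\gamma_d(\zeta)\big)\,d\zeta>0 .
$$
Choose $\Lambda$ to localize the region $|x|\leq|\sigma|+1$, $t\leq1$. For small
$\eps>0$ consider the open system and the measure $\pi$ with
$M=\lceil\Lambda L\rceil$ and with the positive densities
$(1-\eps)\rho_\alpha^\pm+\eps/N$. Let $E$ be the event
$|H(\lfloor\sigma L\rfloor,L)-Ld|\leq\eps L$. By Lemma \ref{identity} and Markov's
inequality,
$$
\bP_\pi(E)\leq\exp\big(-L\,[\Sigma-O(\eps|\log\eps|)]\big).
$$
Let $G$ be the set of configurations of the open system from which $E$ has
probability at least $e^{-\eps L}$. For small $\eps$ we get
\be\label{rare}
\pi(G)\leq e^{-\Sigma L/2}.
\ee

\emph{Step 2: the state is close to $\pi$.} Let $\bQ_L$ realize the jump. Let
$\tilde f_t$ be the law, at time $tL$, of the $2M$ sites centred at the bond
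$\lfloor\sigma tL\rfloor$. We bound its Shannon entropy $\Ent(\tilde f_t)$ from
below. Cut the sites into blocks of length $K$. By the chain rule,
$\Ent(\tilde f_t)$ is at least the sum, over the complete blocks, of the
conditional entropy of the block given the sites on its left. If $\tilde f_t$ is
invariant under the permutations of a block, this conditional entropy is at least
$$
K\,\bE\Ent(\text{empirical density of the block})-N\log(K+1).
$$
For fixed $K$ the conditional entropy is uniformly continuous in total variation.
So by (\ref{exch}) these bounds hold up to a total error $o(L)$, on average over
$t\in[0,1]$. Now average over the $K$ possible positions of the cuts, use
(\ref{strong}), and take $K$ large. For large $L$ we find a time $t_L\in[0,1]$ with
$$
\Ent(\tilde f_{t_L})\geq M\big(\Ent(\rho^-)+\Ent(\rho^+)\big)-\eps L .
$$
The empirical densities of the two halves tend to $\rho^\pm$. So the mean of
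$-\log\pi$ under $\tilde f_{t_L}$ is at most
$M(\Ent(\rho^-)+\Ent(\rho^+))+C\eps L$, with $C$ independent of $\eps$. Thus the
relative entropy of $\tilde f_{t_L}$ with respect to $\pi$ is at most
$(C+1)\eps L$. The entropy inequality and (\ref{rare}) give
$$
\tilde f_{t_L}(G)\leq\frac{(C+1)\eps L+\log2}{\Sigma L/2}\leq\frac12
$$
for small $\eps$ and large $L$.

\emph{Step 3: contradiction.} Move the origin to the bond
$\lfloor\sigma t_LL\rfloor$ and the time $t_LL$. Consider the event that the
configuration at that time is not in $G$ and that $E$ occurs afterwards. It is
negligible, by the Markov property, the definition of $G$ and localization. But
$E$ has $\bQ_L$-probability tending to one. Hence $\tilde f_{t_L}(G)\to1$, which
contradicts Step 2.
\end{proof}

\subsection{Reduction to a straight jump}

\begin{lemma}\label{curve}
Let $h\in\cH$ and let $\xi:[0,1]\to\bR$ be Lipschitz. For almost every $t_0$, each
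blow-up $\hat h$ of $h$ at $(\xi(t_0),t_0)$ has the following properties. It
satisfies $\hat h(\sigma t,t)=td$ for all $t\in\bR$, where $\sigma=\xi'(t_0)$ and
$d\in\bR^N$. It has no violation whose box is disjoint from the line $x=\sigma t$.
\end{lemma}

\begin{proof}
The first property holds whenever $\xi$ and $h(\xi(\cdot),\cdot)$ are
differentiable at $t_0$. Let $\Gamma$ be the graph of $\xi$. Suppose that the
second property fails at $t_0$. Then there are rational $z,\eps$ and an integer $A$
such that $h$ has $(z,\eps)$-violations of arbitrarily small size $|\ell|$ whose
boxes are disjoint from $\Gamma$ and lie within distance $A|\ell|$ of
$(\xi(t_0),t_0)$.

Fix $z,\eps,A$, and suppose that the set of such $t_0$ has outer measure $\eta>0$.
Apply the Vitali covering lemma to the intervals $[t_0-A|\ell|,t_0+A|\ell|]$. It
gives a finite family of these violations with disjoint boxes and total size at
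least $\eta/(20A)$. The family can be chosen in any neighbourhood of $\Gamma$, and
it lies at a positive distance from $\Gamma$. So we can choose any number of such
families, disjoint from each other. This contradicts Proposition \ref{packing}.
\end{proof}

\begin{theorem}\label{entropy}
Every $h\in\cH$ is an entropy solution.
\end{theorem}

\begin{proof}
Fix a regular $z$, write $c=c_z$, and let $\psi$ be either $\psi_z$ or $-\psi_z$.
Put
$$
m=\max_{h\in\cH}\Big(\psi(0,1)-\max_{|x|\leq c}\psi(x,0)\Big).
$$
By Lemma \ref{compact} the maximum is attained, and every $h\in\cH$ satisfies
\be\label{rate}
\psi(x,t)\leq\max_{|x'-x|\leq c\ell}\psi(x',t-\ell)+m\ell,\qquad0<\ell\leq t .
\ee
By the intermediate value theorem it is enough to show that $m\leq0$. Suppose that
$m>0$, and let $h$ be a maximizer.

Starting from $(0,1)$, apply (\ref{rate}) $k$ times with $\ell=1/k$. At each step
$\psi$ drops by at most $m/k$. The total drop is at least $m$, so it is exactly
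$m/k$ at each step. Letting $k\to\infty$ we get a $c$-Lipschitz curve $\xi$, with
$\xi(1)=0$, along which $\psi$ increases at rate $m$. By (\ref{rate}) with
$\ell=t$,
\be\label{top}
\psi(x,t)\leq\psi(\xi(t),t)\qquad\text{in the triangle }|x|\leq c(1-t).
\ee

Take a blow-up at a point $P=(\xi(t_0),t_0)$ given by Lemma \ref{curve}, with
$0<t_0<1$. By Lemma \ref{trace} of the Appendix, a second blow-up, at a point of the
line $x=\sigma t$, is a jump. This jump belongs to $\cH$, and $\psi=mt$ on the line.
Let $b^\pm$ be the values of $\partial_x\psi$ on the two sides. Equation
(\ref{transp}) reads
$$
m=(\zeta^\pm-z)\,b^\pm .
$$
If $P$ is not on the right edge of the triangle, (\ref{top}) gives $b^+\leq0$. Hence
$\zeta^+<z$, and in particular $\sigma<c$. In the same way, if $P$ is not on the left
edge, then $\zeta^->z$ and $\sigma>-c$.

If $P$ were on the left edge, $\xi$ would follow that edge after time $t_0$. We would
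have $\sigma=c$, which was just excluded. The right edge is excluded likewise.
Therefore $\zeta^+<z<\zeta^-$, which contradicts Proposition \ref{nojump}.
\end{proof}

\section{Solution of the hydrodynamic equations}\label{solution}

In this section $h$ is any entropy solution and $h_0=h(\cdot,0)$. We record some
elementary facts on $g$. The interval $Z(n)$ is empty exactly when
$n_\alpha<0<n_\beta$ for some $\alpha<\beta$. If $n$ does not have entries of both
signs, then $g(n)=0$. In the remaining case we call $n$ \emph{proper}. Then $Z(n)$
is contained in $(\tau_N,\tau_1)$. On $Z(n)$ the function $\gamma_n$ is strictly
convex and tends to $+\infty$ at both ends.

\subsection{Flow lines}

\begin{lemma}\label{flow}
For every regular $z$, every $(x,t)$ and $0<\ell\leq t$ there are $x'\in\bR$ and
$p\in\Delta$ with $|x'-x|\leq c_z\ell$ and
$$
h_\alpha(x,t)-h_\alpha(x',t-\ell)=\ell\,p_\alpha(\tau_\alpha-z)
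\qquad\text{for all }\alpha .
$$
\end{lemma}

\begin{proof}
The conclusion passes to limits, so a dense set of parameters is enough. For each
$\rho\in\Delta$ the function $\gamma_\rho$ has finitely many zeros. By Fubini's
theorem we may thus assume that $\partial_x\psi_z\neq0$ almost everywhere. Let
$\mathcal Z$ be the null set where $h$ is not differentiable, or
$\partial_th\neq J(\rho)$, or $\partial_x\psi_z=0$. By the coarea formula, almost
every level set of $\psi_z$ meets $\mathcal Z$ in a set of zero length. Since
$\psi_z$ is constant on no open set, we may assume that $(x,t)$ lies on such a level
set.

Let $\xi$ be a backward level curve from $(x,t)$. At almost every time the chain rule
and (\ref{transp}) give $\xi'=z-\bar\tau$. The derivative of $h_\alpha$ along the curve
is then $\rho_\alpha(\tau_\alpha-z)$. We take for $p$ the mean of $\rho$ along the
curve.
\end{proof}

\begin{proposition}\label{admissible}
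For all $x,y\in\bR$ and $t>0$ we have $g\big(h(x,t)-h_0(y)\big)\leq t$.
\end{proposition}

\begin{proof}
Put $n=h(x,t)-h_0(y)$. Each entry of $n$ is nondecreasing in $y$. For $\alpha<\beta$,
Lemma \ref{flow} with $\tau_\beta<z<\tau_\alpha$ gives a value of $y$ at which
$n_\alpha\geq0\geq n_\beta$. So $n_\alpha<0<n_\beta$ holds for no $y$, and $Z(n)$ is not
empty. We may therefore assume that $n$ is proper.

For regular $z$ let $\chi=\partial_z\psi_z$. We have
$\partial_x\chi=\gamma_\rho'(z)\geq c_z^{-2}$, so $(x,t)\mapsto(\chi,t)$ is a
bi-Lipschitz change of variables. Differentiating (\ref{transp}) in $z$ gives
$\partial_t\chi=-\gamma_\rho-(z-\bar\tau)\gamma_\rho'$. In the new variables,
$$
\frac{\partial\psi_z}{\partial t}=\frac{\gamma_\rho(z)^2}{\gamma_\rho'(z)}\geq0,
\qquad
\Big|\frac{\partial\psi_z}{\partial\chi}\Big|
=\frac{|\gamma_\rho(z)|}{\gamma_\rho'(z)}\leq c_z .
$$
Comparing the points $(x,t)$ and $(y,0)$ we get
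$$
\gamma_n(z)\leq t+c_z|\gamma_n'(z)| .
$$
Now let $z$ tend to the minimizer of $\gamma_n$ on $Z(n)$.
\end{proof}

\subsection{Characteristics}

Write $n\preceq n'$ if $n'_\alpha/n_\alpha\geq1$ whenever $n_\alpha\neq0$. This relation
is transitive. It implies $Z(n')\subset Z(n)$ and $g(n)\leq g(n')$.

\begin{proposition}\label{charact}
Let $q\in\bR^N$ be such that $n=q-h(x,t)$ is proper, and let $0<\eps<1$. There is $y$
such that $n'=q-h_0(y)$ is proper, $n\preceq n'$, and
$$
g(n')\geq g(n)+(1-\eps)t .
$$
\end{proposition}

\begin{proof}
Consider the points $(x,t)$ at which $n=q-h(x,t)$ is proper. Say that such a point
$(x',t')$, with vector $n'$, \emph{follows} $(x,t)$ if
$$
|x'-x|\leq(\tau_1-\tau_N)(t-t'),\quad n\preceq n',\quad
g(n')\geq g(n)+(1-\eps)(t-t').
$$
This is a partial order. By the first condition every chain has a limit point. The
vector at that point is $\succeq$ all those of the chain. It is proper, because
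$Z(n)\neq\emptyset$ is a closed condition. By the monotonicity of $g$, the limit point
follows every point of the chain. By Zorn's lemma it is enough to show that each point
with $t>0$ is followed by a different point.

Let $z_0$ be the minimizer of $\gamma_n$ on $Z(n)$. We choose a regular $z\in Z(n)$ and a
neighbourhood $V$ of $z_0$ such that
$$
|\tau_\alpha-z|\geq(1-\eps)|\tau_\alpha-z'|\qquad\text{for all }\alpha
\text{ and all }z'\in V .
$$
If $z_0$ is regular, take $z=z_0$ and $V$ small. Otherwise take $z=z_0+\eta$ and
$V=(z_0-\eta,z_0+\eta)$ with $\eta$ small. Lemma \ref{flow} gives a point $(x',t-\ell)$
with $n'_\alpha=n_\alpha+\ell p_\alpha(\tau_\alpha-z)$. Then $n\preceq n'$ and $z\in Z(n')$.
For $z'\in Z(n')$ we have
$$
\gamma_{n'}(z')=\gamma_n(z')+\ell\sum_{\alpha:\,p_\alpha>0}p_\alpha
\frac{|\tau_\alpha-z|}{|\tau_\alpha-z'|}.
$$
For $z'\in V$ this is at least $g(n)+(1-\eps)\ell$. For $z'\notin V$ the first term alone
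exceeds $g(n)+\ell$, provided that $\ell$ is small.
\end{proof}

\subsection{The variational formula}

\begin{theorem}\label{unique}
For an entropy solution, $h(x,t)$ is the unique maximizer in (\ref{formula}). In
particular an entropy solution is determined by $h_0$.
\end{theorem}

\begin{proof}
The point $h(x,t)$ satisfies the constraints of (\ref{formula}). This is Proposition
\ref{admissible} for $t>0$, and it is clear for $t=0$. Let $q=h(x,t)+\delta$, where
$\delta\neq0$, $\sum_\alpha\delta_\alpha=0$ and $\sum_\alpha\tau_\alpha\delta_\alpha\geq0$.
We have to find $y$ with $g(q-h_0(y))>t$.

Lemma \ref{zeros} of the Appendix gives $\alpha<\beta$ such that
$\delta_\alpha>0>\delta_\beta$, the entries of $\delta$ between them vanish, and
$\gamma_\delta>0$ on $(\tau_\beta,\tau_\alpha)$. Put $e=e_\alpha-e_\beta$. For small
$\eta>0$ we have $\gamma_{\delta-\eta e}\geq2\eta$ on that interval. Apply Proposition
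\ref{charact} to the point $h(x,t)+\eta e$, with $\eps t\leq\eta$. We get $y$ such that
$$
n'=h(x,t)+\eta e-h_0(y)
$$
is proper, $\eta e\preceq n'$, and $g(n')\geq t-\eta$.

Now let $n=q-h_0(y)=n'+\delta-\eta e$. We have $n_\alpha>0>n_\beta$, so
$Z(n)\subset(\tau_\beta,\tau_\alpha)$. The vectors $n$ and $n'$ agree strictly between
$\alpha$ and $\beta$. Since $n'$ is proper, its entries are nonnegative up to $\alpha$ and
nonpositive from $\beta$ on. Hence $Z(n)\subset Z(n')$. On $Z(n)$ we therefore have
$\gamma_n\geq g(n')+2\eta\geq t+\eta$, and so $g(n)>t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{compact}, up to a negligible event $h^L$ lies in any given neighbourhood of
the compact set $\cH$. Since $h^L(\cdot,0)\to h_0$, some $h\in\cH$ has initial data $h_0$.
By Theorems \ref{entropy} and \ref{unique} it is the only one, and it is given by
(\ref{formula}). This proves 2). By compactness and uniqueness, a function that is close
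enough to $\cH$, and whose initial data are close enough to $h_0$, is within $\eps$ of $h$
on $\cK$. This proves 1). The laws of the process thus realize $h$, and 3) follows from
Proposition \ref{LE}.
\end{proof}

\begin{remark}\label{ring}
On a ring of $L$ sites, extend the configuration periodically and define the set of limit
profiles in the same way. By localization at a smaller scale, each of them agrees on every
small enough box with a translate of an element of $\cH$. So it satisfies (\ref{MP}) for
small $\ell$, and by iteration for all $\ell$. Theorem \ref{unique} and the proof of
Proposition \ref{LE} apply without change. Hence Theorem \ref{main} holds on the ring.
\end{remark}

\appendix

\section{Technical results}\label{app}

\begin{lemma}\label{trace}
Let $h$ be a profile defined for all $t\in\bR$, with $h(\sigma t,t)=td$. Suppose that $h$
has no violation whose box is disjoint from the line $x=\sigma t$. Then at all but
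countably many points of this line, every blow-up of $h$ is a jump.
\end{lemma}

\begin{proof}
We treat the side $y:=x-\sigma t>0$, the other one being analogous. Let $\mathcal D$ be the
set of regular rational $z$ with $\gamma_d(z)\neq1$. It is countable and dense. For
$z\in\mathcal D$ consider $\psi=\psi_z/(1-\gamma_d(z))$ as a function of $(y,t)$. Then
$\psi(0,t)=t$.

Away from the boundary $y=0$, (\ref{MP}) holds for small $\ell$ of both signs. So through
each point with $y>0$ passes a level curve of $\psi$, with a uniform Lipschitz constant. It
continues forward and backward in time until it meets the boundary. A curve of value $v$ can
meet the boundary only at time $v$. Curves with different values do not meet.

Fix $t_0$. A level curve through $(\eta,t_0)$ is defined on the whole of $(-\infty,t_0]$ or
of $[t_0,\infty)$. Letting $\eta\to0$ we get a level curve $\xi$ of value $t_0$, with
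$\xi(t_0)=0$, defined on one of these half-lines. Suppose that it is $(-\infty,t_0]$. Then
$\xi(t)>0$ for $t<t_0$. We claim that $\psi$ is nondecreasing in $y$ on the wedge
$$
W=\{(y,t):\ t<t_0,\ 0<y<\xi(t)\}.
$$
A forward level curve of value $v\neq t_0$ that starts in $W$ cannot meet $\xi$. So it
reaches the boundary before time $t_0$, and it does so at time $v$. In particular
$\psi\leq t_0$ on $W$. Now let $(y,t)$ and $(y',t)$ be points of $W$ with $y<y'$, and suppose
that their values satisfy $v>v'$. The curve from $y'$ reaches the boundary at time $v'$, when
the curve from $y$ has not yet reached it. So the two curves meet, which is impossible. This
proves the claim. If $\xi$ is defined on $[t_0,\infty)$, reversing time shows that $\psi$ is
nonincreasing in $y$ on the corresponding wedge.

Call a time $t$ good if $\partial_x\psi_z$ does not take both signs near $(0,t)$ in $y>0$. We
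have shown that, for every $t_0$, either all $t<t_0$ or all $t>t_0$ are good. So at most one
time is not good. Hence all but countably many times are good for every $z\in\mathcal D$.

In a blow-up at such a time, $\partial_x\psi_z=\gamma_\rho(z)$ has one weak sign on the whole
side, for each $z\in\mathcal D$. So the densities $\rho,\rho'$ at almost any two points of
that side satisfy $\gamma_\rho\gamma_{\rho'}\geq0$ on $\mathcal D$. The zeros and poles of
$\gamma_\rho$ are real and simple. As $z$ increases, its sign changes from $-$ to $+$ at a zero
and from $+$ to $-$ at a pole. Thus $\gamma_\rho$ and $\gamma_{\rho'}$ have the same zeros and the
same poles. Both behave as $-1/z$ at infinity, so $\rho=\rho'$. The blow-up has a constant
density on each side and equals $td$ on the line. It is therefore a jump.
\end{proof}

\begin{lemma}\label{zeros}
Let $\delta\in\bR^N$ be nonzero, with $\sum_\alpha\delta_\alpha=0$ and
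$\sum_\alpha\tau_\alpha\delta_\alpha\geq0$. There are consecutive elements $\alpha<\beta$ of the
support of $\delta$ such that $\delta_\alpha>0>\delta_\beta$ and $\gamma_\delta>0$ on
$(\tau_\beta,\tau_\alpha)$.
\end{lemma}

\begin{proof}
Let $M$ be the size of the support and $A=\sum_\alpha\tau_\alpha\delta_\alpha$. At infinity
$\gamma_\delta=-Az^{-2}+O(z^{-3})$. So $\gamma_\delta$ has at most $M-2$ zeros, counted with
multiplicity, and at most $M-3$ if $A=0$.

Among the $M-1$ pairs of consecutive nonzero entries, let $k_1$ have signs $(+,-)$ and $k_2$ have
signs $(-,+)$. A pair with equal signs gives at least one zero between its two poles. For a pair
$(+,-)$, the function tends to $+\infty$ at both ends of the interval. If the lemma is false, each
such pair gives at least two zeros. Altogether we get at least $M-1+k_1-k_2=M-k$ zeros, where
$$
k={\bf 1}\{\text{first nonzero entry}<0\}+{\bf 1}\{\text{last nonzero entry}>0\}.
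$$
If $A=0$ this is a contradiction, since $k\leq2$. If $A>0$, then $\gamma_\delta$ is negative near
infinity, so it has at least $k$ more zeros on the two unbounded intervals. This gives $M$ zeros,
which is again a contradiction.
\end{proof}

\end{document}
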